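\documentclass[12pt]{amsart}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{define}[theorem]{Definition}
\DeclareMathOperator{\dv}{div}

\title{A uniform bound on the number of bridge spheres of a link}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, up to homeomorphism, the number of $n$-bridge spheres of a link in $S^3$ is bounded by a constant that depends on $n$ alone. For hyperbolic links the same is true up to ambient isotopy.
\end{abstract}

\maketitle

\section{Introduction}

A link usually has several bridge spheres with a given number of bridges, and it is natural to ask how many. Coward \cite{Co} proved that for a hyperbolic knot the number is finite, by means of an algorithm that lists them. The length of his list depends on a triangulation of the knot exterior. In this paper we remove from his finiteness theorem both the hypothesis on the knot and the dependence on it.

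\begin{theorem}\label{main}
For each $n$ there is a number $C(n)$ such that the following hold for every link $L$ in $S^3$.
\begin{enumerate}
\item Up to orientation-preserving homeomorphism of $(S^3,L)$, there are at most $C(n)$ $n$-bridge spheres for $L$.
\item If $L$ is hyperbolic, there are at most $C(n)$ up to ambient isotopy preserving $L$.
\end{enumerate}
\end{theorem}

The spheres need not be minimal or unperturbed. A bridge position, up to isotopy through bridge positions, amounts to a bridge sphere with a preferred side, up to homeomorphism. Ozawa \cite{Oz2} conjectured that each link has finitely many for each $n$. We obtain a uniform version.

\begin{corollary}
Every link has at most $2C(n)$ $n$-bridge positions.
\end{corollary}

Bridge spheres have been classified for the unknot and 2-bridge knots by Otal \cite{Ot}, and for torus knots by Ozawa \cite{Oz1}. Jang \cite{Ja} showed that a prime non-split link has finitely many 3-bridge spheres up to homeomorphism, but may have infinitely many up to isotopy. So (2) is false without a hypothesis on $L$. The finiteness theorems of Johannson \cite{Jo} and Li \cite{Li} for Heegaard splittings treat one manifold at a time. The bound of Lackenby and Tsvietkova \cite{LT} on the number of essential surfaces depends on the volume.

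We do not obtain an explicit $C(n)$. Its growth must be at least exponential. Indeed, close up a pure braid on $c\ge3$ strands whose linking numbers are positive and distinct. No homeomorphism permutes the components, and by perturbing we can share $n$ bridges among them in $\binom{n-1}{c-1}$ ways.

As in \cite{Co}, we begin by untelescoping a bridge sphere. The result is a union of incompressible and strongly irreducible planar surfaces, which we call a \emph{system}. Most of the work goes into the following statement.

\medskip\noindent\textbf{Theorem \ref{hyp}.} \emph{In a finite-volume hyperbolic submanifold of $S^3$ of Heegaard genus at most $h$, the number of isotopy classes of systems with at most $k$ boundary curves is bounded in terms of $h$ and $k$.}
\medskip

There are two difficulties. The first is that no triangulation of bounded size is available, so we measure surfaces by area. Theorem \ref{area} carries a strongly irreducible surface from one extreme position to the other through surfaces of area $O(|\chi|)$. Its proof is a discrete form of Pitts' min-max argument \cite{Pi}, with the discs of Meeks and Yau \cite{MY} as its only minimal surfaces.

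The second is that the volume is unbounded, so that there are many places where a surface of small area might lie. We show that it either lies near a fixed reference surface or can be simplified by drilling out short geodesics from a bounded list. The topological positioning arguments adapt ideas from \cite{BDS}, \cite{BSS} and \cite{STo}.

Section 2 contains preliminaries, and Section 3 the area bound. In Section 4 we treat Seifert fibred pieces and essential tori, and deduce Theorem \ref{main} from Theorem \ref{hyp}. Section 5 proves Theorem \ref{hyp}.

\section{Preliminaries}

An \emph{$n$-bridge sphere} cuts $(S^3,L)$ into two trivial tangles of $n$ arcs. Throughout, $W$ is a compact connected irreducible 3-dimensional submanifold of $S^3$ with non-empty boundary.

The surfaces we count are compact, planar and properly embedded. They have no closed components, and their sides are marked $+$ and $-$. A simple closed curve in such a surface $S$ is \emph{trivial} if it bounds a disc in $S$, and \emph{essential} otherwise. It is \emph{peripheral} if it is parallel into $\partial S$.

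A compression disc has interior disjoint from all of $S$. Its boundary is a \emph{compression curve}, and takes the sign of the side on which the disc lies. We call $S$ \emph{strongly irreducible} if it has compression curves of both signs, and any two of opposite signs meet.

Suppose that two surfaces share a subsurface whose complement in each consists of discs. By irreducibility they are related by an isotopy that fixes the subsurface. We call this a \emph{disc swap}. If the discs avoid some further surface, and that surface has no component inside a ball, the isotopy can avoid it too.

\begin{lemma}\label{ball}
Let $B$ be a ball in the interior of $W$ with $\partial B$ transverse to $S$. If $B$ contains an essential curve of $S$, then some curve of $S\cap\partial B$ bounds a compression disc lying close to $S\cup\partial B$. If $S$ is strongly irreducible, $B$ does not contain compression curves of both signs.
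\end{lemma}

\begin{proof}
If all curves of $S\cap\partial B$ are trivial then, since $\partial S$ is outside $B$, the discs they bound cover $S\cap B$. So there is an essential one. Take one that is innermost on $\partial B$, and surger its disc along discs of $S$. A parallel copy of this curve misses $B$, which gives the last assertion.
\end{proof}

\begin{define}
A surface $F\subset W$ is a \emph{system} if it satisfies these conditions.
\begin{enumerate}
\item Its boundary curves are homotopically non-trivial in $W$.
\item Disjoint curves on one component have linking number zero in $S^3$.
\item Each component carries either no compression curves, or compression curves of both signs, any two of opposite signs meeting.
\end{enumerate}
The \emph{size} of $F$ is its number of boundary curves.
\end{define}

On a torus in $S^3$, parallel curves of slope $(p,q)$ have linking number $pq$ in a suitable basis. So (2) gives the \emph{two slope rule}: the essential curves in which systems can meet a given torus transversely have only two possible slopes. On the boundary of a solid torus these are the meridian and a longitude.

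Let $H$ be a strongly irreducible component of a system, and compress it maximally to each side. The union $X$ of the two compression bodies is the \emph{hull} of $H$. It is unique up to isotopy \cite{Bo}, and $\pi_1H\to\pi_1X$ is onto. The compressed surfaces form its \emph{frontier}, which contains no discs or spheres. The frontier is incompressible outwards by maximality, and inwards by Casson and Gordon \cite[Theorem 2.1]{CG}.

We may take the hulls to be disjoint from one another and from the other components. The frontiers and the incompressible components then form an incompressible system. In particular, a component has the same compression curves whether or not the other components are present.

In the next lemma a \emph{marker} is a compression curve. In Section 4 we shall also allow an isotopy-invariant family of signed arcs as markers, provided that markers of opposite signs still always meet.

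\begin{lemma}\label{levels}
Let $H$ be strongly irreducible in $X$, and let $\Delta\times[0,1]$ be a product neighbourhood of a properly embedded surface in $X$. After an isotopy of $H$ rel boundary, there are levels $\Delta_u,\Delta_v$ transverse to $H$ such that either
\begin{enumerate}
\item[(a)] no marker misses $\Delta_u\cup\Delta_v$, or
\item[(b)] $u=v$, and markers of both signs miss $\Delta_u$.
\end{enumerate}
Moreover, no circle of intersection bounds a disc in $\Delta_u\cup\Delta_v$.
\end{lemma}

\begin{proof}
By shrinking compression discs, choose an isotopy that starts with a negative marker missing a level and ends with a positive one doing so. For each sign, the times at which a marker of that sign misses some level form an open set. At a time in neither set we have (a).

Otherwise, at some time a negative marker misses some $\Delta_u$ and a positive one misses some $\Delta_v$. If no marker misses both levels we have (a). If one does, then (b) holds for one of the levels.

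An innermost circle bounding a disc in a level cannot be a compression curve, since a parallel copy would contradict (a) or (b). So it can be removed by a disc swap, which preserves (a) and (b).
\end{proof}

\begin{lemma}\label{handle}
Fix a handlebody and a closed 1-manifold in its boundary. Up to isotopy rel boundary, the 1-manifold bounds only finitely many surfaces that are incompressible or strongly irreducible.
\end{lemma}

\begin{proof}
Let $\Delta$ be a collection of discs that cuts the handlebody into a ball. Apply Lemma \ref{levels}, or in the incompressible case just remove circles of intersection. Lemma \ref{ball} excludes (b). So the surface meets $\Delta_u\cup\Delta_v$ in arcs, and meets the complementary balls in incompressible surfaces, which are discs. It is determined by the arcs.
\end{proof}

Call a hull $X$ \emph{shallow} if the group of some frontier component has finite index in $\pi_1X$. By \cite[Theorem 10.5]{He}, $X$ is then a solid torus, or an $I$-bundle with that surface as a component of its horizontal boundary. In the first case $\partial H$ consists of longitudes. So for $H$ of given size there are finitely many pairs $(X,\partial H)$ up to homeomorphism. Thus Lemma \ref{handle} bounds, in terms of the size, the number of surfaces with a given shallow hull, up to isotopy in that hull.

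\begin{lemma}\label{off}
Let $P$ be a connected strongly irreducible system. Let $F$ be a surface that is disjoint from $P$ and incompressible in its complement. Then $F$ can be isotoped, in the complement of $P$, off the hull of $P$. Hence $F$ is incompressible.
\end{lemma}

\begin{proof}
The hull is a regular neighbourhood of $P$ and some compression discs. Disc swaps remove the circles in which $F$ meets these discs. The last statement follows because the frontier is incompressible.
\end{proof}

We use untelescoping \cite{ST,HS} in the form of \cite[Proposition 2.1]{Co}, taking the union of all the thin and thick surfaces. For the uniqueness of amalgamation see \cite[Proposition 3.1]{La}.

\begin{proposition}\label{untel}
Let $\Sigma$ be an $n$-bridge sphere for a non-split link with exterior $M$. There is a system in $M$ of size at most $4n^2$ whose complementary regions are handlebodies, and which, once divided into its thin and thick levels, determines $\Sigma$ up to isotopy by amalgamation.
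\end{proposition}

Condition (2) in the definition of a system holds here because every component comes from $\Sigma\cap M$ by compression.

\section{Isotoping surfaces to have small area}

In this section the interior of $W$ carries a complete finite-volume metric $g$ of curvature at most $-1/4$, whose ends are hyperbolic cusps. Surfaces are smooth, and far out in the cusps they are totally geodesic annuli.

Let $B$ be a ball with boundary transverse to $S$. Write $S_B$ for what remains of $S$ when we delete the interior of $B$ and the interiors of all discs of $S$ bounded by curves of $S\cap\partial B$. We call $S$ and $S'$ \emph{neighbours across $B$} if $S_B=S'_B$ and they are related by an isotopy fixing this subsurface. Neighbours share every essential curve that misses the interior of $B$.

\begin{theorem}\label{area}
There is a universal constant $C_0$ with the following property. Let $S$ be a system with no annular component.
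\begin{enumerate}
\item If $S$ is incompressible, it is isotopic to a surface of area at most $C_0|\chi(S)|$.
\item Suppose that exactly one component of $S$ is strongly irreducible. For every small $r>0$ there are surfaces $S_1,\dots,S_q$, isotopic to $S$ and of area at most $C_0|\chi(S)|$, such that:
\begin{itemize}
\item consecutive surfaces are neighbours across a ball of diameter at most $2r$ that contains no essential curve of either;
\item $S_1$ has a negative compression curve and $S_q$ a positive one, each in a ball of diameter at most $10r$.
\end{itemize}
\end{enumerate}
\end{theorem}

The proof occupies the rest of this section. All surfaces considered are obtained from the given one by compactly supported isotopy, and $\chi$ is their Euler characteristic.

In the cusps write $g=dz^2+e^{-2z}g_T$ with $z\ge0$, and put $z=0$ elsewhere. Let $D=10^6$. Define a metric $g_0\ge g$ by replacing $e^{-z}$ with a non-increasing function that agrees with it for $z\le3D$ and is eventually constant. Write $B(x,\rho)$ for an open $g_0$-ball.

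The two Levi-Civita connections differ by a $g_0$-bounded tensor. So for small $r$, all $g_0$-balls of radius at most $100r$ are embedded and strictly $g$-convex. A ball is \emph{small} if it lies in some $B(x,r)$, and \emph{round} if it is a closed $g_0$-ball of radius less than $r$. Areas are measured in $g$.

Call a surface \emph{pinched} if a small ball contains a compression curve. By Lemma \ref{ball}, an unpinched surface has no essential curve in a small ball. Suppose that $S$ is pinched and $S'$ is a neighbour across a small ball $B$. Enlarge the ball containing the curve so that it contains or misses $B$. Lemma \ref{ball} then gives $S'$ a compression curve of the same sign in a ball of radius $4r$. Curves of opposite signs meet but cannot lie in one ball. So a pinched surface has a well-defined sign, which it shares with its pinched neighbours.

From now on neighbours are taken across small balls. In case (1), let $w$ be the infimum of area. In case (2), consider sequences of neighbours that run from a negatively pinched surface to a positively pinched one. These exist, because any compression disc can be shrunk, and an isotopy can be broken into isotopies supported in small balls. Let $w$ be the infimum, over such sequences, of the greatest area of an unpinched term.

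It suffices to bound $w/|\chi|$, since a run of unpinched terms between pinched terms of opposite signs is then as required. We suppose that $w/|\chi|$ exceeds a large universal constant, and seek a contradiction.

\subsection*{Replacement in a ball}
Let $S$ be unpinched, and let $B$ be round with $\partial B$ transverse to $S$. A \emph{$B$-replacement} of $S$ is obtained by capping off $S_B$ with disjoint discs in $B$.

Disjoint curves on the boundary of a strictly convex ball bound disjoint embedded least area discs in it \cite{MY}. These also minimise area among all singular discs in $W$, by nearest point projection in the universal cover. After smoothing corners we obtain replacements whose discs are as close to least area as we wish. We call these \emph{tight}. They increase area by an arbitrarily small amount at most.

If $B$ and $C$ are disjoint, then replacements in $B$ and $C$ commute, provided that the same discs are used. In either order we delete the maximal discs of $S$ bounded by curves on $\partial B\cup\partial C$, and cap off.

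Call $B$ \emph{good} for $S$ if some $B$-replacement has area less than $w$. Say that $S$ is \emph{concentrated at $x$} if its area outside $\{z\ge D\}\cup B(x,100r)$ is at most $w/10$.

\begin{lemma}\label{good}
If $r$ is small, there is $\eta\in(0,1)$ such that every unpinched $S$ that has area less than $w+\eta$, and is not concentrated at $x$, has a good ball disjoint from $B(x,8r)$.
\end{lemma}

\begin{proof}
We construct a vector field along $S$ with large total divergence. Let $\lambda\,ds$ be the complete hyperbolic metric conformal to the induced metric $ds$, so that $\int_S\lambda^2=2\pi|\chi|$. Lift a component of $S$ to a map $f\colon\mathbb H^2\to\widetilde W$.

For $y\in\mathbb H^2$ put $\rho_y=2\log\cosh\bigl(\tfrac12 d(f(y),\cdot)\bigr)$. Then $|\nabla\rho_y|\le1$. By Hessian comparison, the Hessian of $\rho_y$ is bounded and has trace at least $1/2$ on every 2-plane. Fix a smooth radial bump function $b$ of integral one on $\mathbb H^2$, and set
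\[
V(p)=\int_{\mathbb H^2}b(d(p,y))\,\nabla\rho_y(f(p))\,dy .
\]
This descends to a field along $S$. For a universal $\beta$, and a constant $c_W$ depending on $W$,
\[
|V|\le1,\qquad \dv_SV\ge\tfrac12-\beta\lambda,\qquad |\nabla V|\le c_W+\beta\lambda .
\]

We cut $V$ off in the cusps and near $x$. Let $\psi(z)$ decrease from $1$ to $0$ on $[D,2D]$, with $|\psi'|\le2/D$. If $z(x)>2D+1$, put $\xi=\psi V$.

Otherwise let $d$ be the distance from $x$. Let $\psi_x(d)$ increase from $0$ to $1$ on $[20r,30r]$, with $\psi_x'\le1/r$. Fix $r_1<1$, independent of $r$ and $x$, with $B(x,2r_1)$ embedded. Choose a function $\phi$ that vanishes on $[0,10r]$, is non-decreasing on $[0,r_1]$, equals $d^2/r$ on $[20r,30r]$ and $1000r$ on $[40r,r_1]$, and falls to zero on $[r_1,2r_1]$ with derivative $O(r)$.

The field $V'=(\phi(d)/d)\nabla d$ has norm at most $100$. Its divergence on any 2-plane is at least $\min(2\phi/d^2,\phi'/d)$. This is $2/r$ where $\psi_x'\ne0$, and at least $-O(r)$ everywhere. Put $\xi=\psi(\psi_xV+V')$.

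In both cases $\xi$ vanishes on $B(x,10r)$. For small $r$ we have $\dv_S\xi\ge\frac12\psi\psi_x-\beta\lambda-10^{-3}$, where $\psi_x=1$ in the first case. As $S$ has area less than $2w$ and is not concentrated at $x$,
\[
\int_S\dv_S\xi\ \ge\ \frac w{20}-\beta\sqrt{4\pi|\chi|w}-\frac w{500}\ \ge\ \frac w{100}.
\]

Fix a partition of unity on $\{z\le2D\}$ subordinate to $m$ balls of radius $r/2$. One of the resulting summands $\xi_i$ of $\xi$ has total divergence at least $w/100m$. Also $\int_S(|\xi_i|^2+|\nabla\xi_i|^2)$ is bounded independently of $S$ and $x$. Bounding area by energy, we find that for $0\le s\le1$ the map $\exp(-s\xi_i)$ has area at most
\[
\operatorname{area}(S)-sw/100m+Ks^2,
\]
with $K$ independent of $S$ and $x$. So a suitable $s$ reduces area by some fixed $\eta>0$.

This deformation takes place in a round ball $B$ that misses $B(x,8r)$. It fixes $S_B$ and turns the discs of $S-S_B$ into singular discs. Hence $B$ is good.
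\end{proof}

\subsection*{Contraction}
Concentrated surfaces are dealt with by ambient flows. Let $Z_\infty=u(z)\partial_z$, where $u\ge0$ vanishes near $0$, $u'\le3/D$ everywhere, and $u\ge1$, $u'<0$ for $z\ge D-1$. Its symmetrised derivative has eigenvalues $u',-u,-u$. Its flow does not increase $g_0$-lengths in $\{z\ge D-1\}$.

If $z(x)\le2D$, let $Z_x=-v(d)\nabla d$, where $d$ is the distance from $x$. Here $v\ge0$ is a fixed function of small support, with $v(d)=2d$ near $0$ and $v'\ge-\alpha$. The symmetrised derivative of $Z_x$ is at most $\alpha$ everywhere, and at most $-2$ near $x$. We take $\alpha<10^{-6}$ with $10\alpha<-u'$ on $[D-1,3D]$. If $z(x)>2D$, let $Z_x=0$.

For a set $\Xi$ of at most five points, let $\mathcal Z(\Xi)$ be the convex set of fields $Z_\infty+\sum c_xZ_x$ with $c_x\ge0$, $\sum c_x\le10$, and $c_x\ge1$ for $x\in\Xi$. For small $\tau$ and $r$, the flow of such a field for time $s\le\tau$ has these properties:
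\begin{itemize}
\item on $\{z\ge D\}$, and on $B(x,100r)$ for $x\in\Xi$, it multiplies areas by at most $e^{-s/2}$;
\item elsewhere it multiplies areas by at most $e^{s/100}$;
\item it takes small balls in $B(x,50r)$, for $x\in\Xi$, to small balls.
\end{itemize}
Write $\Phi_Z$ for the time $\tau$ map.

Suppose that $S$ has area at most $w/10$ outside the contracted sets. After decreasing $\eta$, we see that if $S$ has area less than $w+\eta$, then $\Phi_Z(S)$ has area less than $w$. If $S$ has area less than $w$, this remains so throughout the flow. Together with Lemma \ref{good}, this already gives the contradiction in case (1).

\subsection*{Lowering a sequence}
Call a surface \emph{low} if it is pinched or has area less than $w$. Divide the low surfaces into \emph{classes} by identifying neighbours, and identifying pinched surfaces of the same sign. By the definition of $w$, the two signs lie in different classes. The class is constant along an isotopy through surfaces of area less than $w$, since this can be broken into $C^1$-small moves in small balls.

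We shall assign a class $[S]$ to every $S$ that is pinched or has area less than $w+\eta$, so that neighbours receive the same class. Applied to a nearly optimal sequence, this is a contradiction. A pinched surface receives its own class. Let $S$ be unpinched.

If $S$ is concentrated at $x$, let $[S]$ be the class of $\Phi_Z(S)$ for $Z\in\mathcal Z(\{x\})$. This is independent of $Z$ by convexity. It is independent of $x$ because any two of the sets $\mathcal Z(\{x\})$ meet. Adding to $\Xi$ the centres of the balls involved, we obtain the following.

\smallskip\noindent$(*)$ \emph{Let $S$ be concentrated, and let $S'$ be obtained from it by one or two replacements of area less than $w+\eta$. If $S'$ has area less than $w$, then $S'\in[S]$. If $S'$ is unpinched and concentrated, then $[S']=[S]$.}
\smallskip

If $S$ is nowhere concentrated, let $[S]$ be the class of any replacement of area less than $w$. Two replacements in the same ball are neighbours. Tight replacements in disjoint good balls have a common low neighbour, namely the replacement in both. If two good balls meet, Lemma \ref{good} gives a third that is disjoint from both. So $[S]$ is well defined.

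Now let $S$ be unpinched, and let $S'$ be a neighbour across $B$. By enlarging $B$ we may take it to be round.

Suppose first that $S'$ is pinched. The ball containing its compression curve must meet $B$. If $S$ is concentrated, then for suitable $Z$ the surface $\Phi_Z(S')$ is a neighbour of $\Phi_Z(S)$, and is pinched with the same sign as $S'$. If $S$ is not concentrated, take a good ball $C$ for $S$ that misses both balls. A low $C$-replacement of $S$ is a neighbour of a $C$-replacement of $S'$, and the latter still contains the curve. Either way $[S]=[S']$.

Suppose next that $S'$ is unpinched, and let $T$ be a common tight $B$-replacement of $S$ and $S'$. By symmetry it suffices to show that $[S]=[T]$, and by the previous paragraph we may assume $T$ unpinched. If $S$ is concentrated, apply $(*)$ to $T$, or to a replacement of $T$ of area less than $w$.

If $S$ is not concentrated, choose, before choosing $T$, a good ball $C$ for $S$ that misses $B$. Provided that the replacements are tight enough, the replacement $T'$ in both $B$ and $C$ has area less than $w$ and lies in $[S]$. It also lies in $[T]$, by definition or by $(*)$. This proves Theorem \ref{area}. \qed

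\section{The count}

From now on $\partial W$ consists of tori. The word \emph{bounded} means bounded in terms of the integers in the statement being proved. We count in three steps.

\smallskip\noindent\textbf{Step 1:} Count systems in hyperbolic and in Seifert fibred manifolds.

\noindent\textbf{Step 2:} Count systems in manifolds with boundedly many such pieces.

\noindent\textbf{Step 3:} Show that the exterior of a non-split link with an $n$-bridge sphere is of this kind.
\smallskip

The proof of the hyperbolic case is postponed to Section 5.

\begin{theorem}\label{hyp}
If $W$ is finite-volume hyperbolic and has Heegaard genus at most $h$, then it contains boundedly many isotopy classes of systems of size at most $k$.
\end{theorem}

Call two surfaces \emph{equivalent} if they are related by a homeomorphism of $W$ whose restriction to $\partial W$ is isotopic to the identity. If the homeomorphism takes each boundary curve of the surface to itself, it can be corrected in a collar so as to fix $\partial W$. Thus, for surfaces with given boundary, requiring $\partial W$ to be fixed pointwise costs only a bounded factor. This allows us to glue equivalences along tori.

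\begin{proposition}\label{seifert}
If $W$ is Seifert fibred and has at most $h$ boundary tori, then it contains boundedly many systems of size at most $k$ up to equivalence.
\end{proposition}

\begin{proof}
The base is planar, with at most two cone points \cite{Bu}. We induct on its number of boundary circles and cone points.

Apart from boundary parallel annuli, an incompressible system is vertical or horizontal. The vertical ones correspond to collections of arcs in the base. There are boundedly many of these, up to homeomorphisms fixing the boundary and the cone points. A horizontal one consists of fibres of a fibration over the circle, so it is determined by its homology class when coherently oriented. As $W\subset S^3$, this class is determined by the boundary, for which the two slope rule leaves boundedly many choices.

We may therefore fix the incompressible components and the hulls, and count the surfaces $H$ with a given hull $X$ that is not shallow. Then $X$ is Seifert fibred, is no more complicated than $W$, and is not a solid torus. Its frontier consists of annuli. So Dehn filling $X$ along $\partial H$ turns $H$ into a bridge sphere for a link with exterior $X$.

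The curves of $\partial H$ generate $H_1(X)$, so they are not all fibres. If $X=T^2\times I$, choose the fibration so that none is a fibre. In all cases there is an essential vertical annulus $A$ whose ends lie on tori where $\partial H$ can be taken transverse to the fibres.

A \emph{bridge arc} is the arc in $H$ of a boundary compression disc whose other arc spans an annulus of $\partial X-\partial H$. The curve that surrounds a bridge arc and the two boundary circles at its ends is a compression curve of the same sign. So a bridge arc meets every compression curve of the opposite sign. Likewise, disjoint bridge arcs of opposite signs must have an end on a common circle.

\smallskip\noindent\textbf{Case 1: There are disjoint bridge arcs of opposite signs.}
If they share just one circle, the bridge sphere is a perturbation of one with at least two bridges. This contradicts strong irreducibility. So they share both circles, and their discs move a component of the link into the sphere.

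Boundary compressing along both discs gives a system $H'$ of the same size. It is incompressible, because no compression curve misses both arcs. So there are boundedly many possibilities for $H'$. We recover $H$ by pushing half of the link component to each side of the sphere.

\smallskip\noindent\textbf{Case 2: There are no such arcs.}
Apply Lemma \ref{levels} to $A$, with bridge arcs as additional markers. An outermost inessential arc of intersection in $A_u$ or $A_v$ would be a bridge arc, and a parallel copy would contradict (a) or (b). So $H$ meets these annuli in spanning arcs only.

Cut $X$ along them. The pieces are solid tori or simpler Seifert fibred manifolds. The cut surface $H'$ meets each new boundary torus transversely to the fibres.

Given $\partial H$, the spanning arcs are determined up to twisting along the annuli. If $A$ joins different tori, full twists in $A_u$ can be absorbed by rotating one of them. Otherwise $A$ separates, and the two slope rule, applied on one side, leaves at most two choices for the twisting in $A_u$. If $u\ne v$, the same rule for the solid torus between $A_u$ and $A_v$ then leaves at most two choices in $A_v$. So we may fix $\partial H'$.

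We claim that $H'$ is incompressible or strongly irreducible, after deleting at most one boundary parallel annulus. Suppose that it has a negative compression curve $c$, say. Then (b) holds, so a positive marker misses $A_u$. The annulus $A_u$ is incompressible and boundary incompressible, and $H$ cuts it into rectangles. So innermost circle and outermost arc arguments make the disc of the marker disjoint from $A_u$.

If the marker is a curve, the claim follows. Otherwise its disc boundary compresses $H'$ across an annulus in a boundary torus. This yields a positive compression disc, unless the component in question is a boundary parallel annulus. In that event the annulus contains $c$ as well as the marker, and so no other component carries a compression curve. This proves the claim.

By induction and Lemma \ref{handle}, there are boundedly many possibilities for $H'$, and hence for $H$.
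\end{proof}

\begin{proposition}\label{jsj}
Suppose that $W$ has at most $h$ boundary tori, and is cut by at most $h$ incompressible tori into Seifert fibred manifolds and hyperbolic manifolds of Heegaard genus at most $h$. Then $W$ contains boundedly many systems of size at most $k$ up to equivalence.
\end{proposition}

\begin{proof}
Let $\mathcal T$ be a minimal such family of tori, so that the fibres of adjacent Seifert pieces do not match. We induct, for all $h$ and $k$ at once, on the greatest number of disjoint, non-parallel, essential, non-peripheral curves in the system $F$.

Isotope the frontiers and the incompressible components to meet $\mathcal T\times[0,1]$ in vertical annuli over essential curves. In each hull $X$, apply Lemma \ref{levels} to $\mathcal T\cap X$. All the resulting curves of intersection are homotopically non-trivial.

Suppose that on some component one of these curves is non-peripheral. On that component, choose one intersection curve from each non-peripheral isotopy class, and call their union $\kappa$. By the two slope rule there are boundedly many possibilities for $\kappa$, up to isotopy in $W$.

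The manifold $W-N(\kappa)$ satisfies our hypothesis with a boundedly larger $h$, since a collar of a torus with parallel curves removed is Seifert fibred. By (a) or (b), $F-N(\kappa)$ is a system in it. The induction applies, and the equivalences it provides extend over $N(\kappa)$.

Otherwise we may isotope $F$ so that all curves of $F\cap\mathcal T$ are peripheral. Minimise their number subject to this condition. No annulus of $F-\mathcal T$ is parallel into $\mathcal T$, since we could push it across together with anything it encloses.

So each annulus of $F-\mathcal T$ that meets $\mathcal T$ is vertical in a Seifert piece. No two of these are adjacent in $F$, and so $|F\cap\mathcal T|\le k$. We may therefore fix $F\cap\mathcal T$. Compression discs can be isotoped off $\mathcal T$, so $F$ meets each piece in a system of bounded size. Now apply Theorem \ref{hyp} and Proposition \ref{seifert}, and glue.
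\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The exterior $M$ of a link with an $n$-bridge sphere has Heegaard genus at most $n$. So (2) follows from Proposition \ref{untel} and Theorem \ref{hyp}.

For (1), suppose first that $L$ is non-split. It suffices to show that $M$ satisfies the hypothesis of Proposition \ref{jsj}, with $h$ bounded in terms of $n$. Let $\mathcal T$ be the JSJ tori, and let $F$ be a system from Proposition \ref{untel}. As in the last proof, using one level in each hull, arrange that $F\cap\mathcal T$ consists of homotopically non-trivial curves. The regions of $M-(F\cup\mathcal T)$ are handlebodies cut along incompressible annuli, so they are handlebodies.

Call a JSJ piece \emph{large} if it contains a non-annular component of $F-\mathcal T$. At most $|\chi(F)|$ pieces are large. No incompressible torus misses $F$. So in a piece that is not large, every boundary torus meets an essential annulus of $F-\mathcal T$. Such a piece is Seifert fibred, and $F$ meets its boundary in fibres.

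Hence no two pieces of this kind are adjacent. Nor is one of them a torus knot exterior, by the two slope rule. So every leaf of the JSJ tree is large or meets $\partial M$. It follows that the number of pieces is bounded.

In a hyperbolic piece, discard the boundary parallel annuli of $F-\mathcal T$ and whatever they enclose. What remains still has handlebody complement, and is cut into discs by boundedly many arcs. The exterior of these arcs is a union of handlebodies along discs, and so is a handlebody. This bounds the Heegaard genus of the piece.

Finally, let $L$ be split. By Haken's lemma, in the form of \cite[Lemma 1.1]{CG}, some splitting sphere meets the bridge sphere in one circle. The bridge sphere is then the sum of bridge spheres for two complementary sublinks. Up to homeomorphism it is determined by these and by a matching of their sides. There are at most $2^n$ sublinks, so (1) follows by induction on $n$.
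\end{proof}

\section{Counting in a hyperbolic manifold}

It remains to prove Theorem \ref{hyp}. We write $M$ for the manifold and $k_0$ for the bound on the size. We use three results from the literature.
\begin{itemize}
\item (Eudave-Mu\~noz and Shor \cite{ES}.) Consider disjoint non-parallel incompressible surfaces with first Betti number less than $b$, none a boundary parallel disc or annulus, in a compact orientable irreducible 3-manifold. Their number is bounded in terms of $b$ and the Heegaard genus.
\item (Futer and Purcell \cite[Theorem 1.3]{FP}.) Let $\Sigma$ be a Heegaard surface for a manifold of curvature at most $-1/4$ with hyperbolic cusps. Let $\gamma$ be the core of an embedded round hyperbolic tube whose meridian disc has area greater than $8\pi|\chi(\Sigma)|$. Then $\gamma$ is isotopic into $\Sigma$, so its exterior has Heegaard genus at most $g(\Sigma)+1$. (Their proof takes as input the Pitts--Rubinstein area bound for sweepouts, on which see \cite{Ke}.)
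\item (Sullivan \cite{Su}.) The number of conjugacy classes of maximal parabolic subgroups of a Kleinian group is bounded in terms of its rank.
\end{itemize}

\subsection*{Constants}
Let $h'=h+k_0^3$. Let $q_0$ be the first of these bounds for genus at most $h'$ and $b=k_0$. Put $A=C_0(q_0+3)k_0$.

Call a geodesic \emph{short} if its length is less than $\epsilon$, where $\epsilon$ will depend on $h$ and $k_0$ only. Fix a Margulis constant. In the cusps, and in the Margulis tubes of short geodesics, define \emph{depth} as the distance from the boundary minus one. Let $\Theta_t$ be the complement of the points of depth greater than $t$.

In a tube the metric is $d\rho^2+\sinh^2\!\rho\,d\theta^2+\cosh^2\!\rho\,dl^2$. Cutting off the terms $e^{-\rho}$ between depths $2$ and $3$ replaces the tube by a hyperbolic cusp. The tube radii tend to infinity as $\epsilon\to0$, so we may choose $\epsilon$ with the following properties.
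\begin{itemize}
\item For every set $\Gamma$ of short geodesics, this construction gives $M_\Gamma=M-\Gamma$ a metric with curvature in $[-4,-1/4]$.
\item If $|\Gamma|\le k_0^3$, then $M_\Gamma$ has Heegaard genus at most $h'$.
\item At depths up to $1$, the meridians of the tubes are longer than $100A$.
\end{itemize}
Each $M_\Gamma$ also admits a hyperbolic structure, by Thurston's theorem.

The manifold $\Theta_1$ has bounded geometry. Fix $\delta<10^{-3}$, depending only on $h$ and $k_0$, such that balls of radius $100\delta$ centred in $\Theta_1$ are embedded. By a $\delta$-ball, a $2\delta$-ball and so on, we mean one centred in $\Theta_1$. We always apply Theorem \ref{area} with $r<\delta/100$.

\subsection*{Three lemmas}
In these lemmas $W=M_\Gamma$.

\begin{lemma}\label{assemble}
If $W$ contains boundedly many connected systems of size at most $k$, up to isotopy, then the same is true of systems with boundedly many components, each of size at most $k$.
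\end{lemma}

\begin{proof}
First place the non-annular frontier components and incompressible components, one at a time. Let $R$ be the union of those already placed. Let $F$ and $F'$ be two positions for the next one that are isotopic in $W$, and make them meet minimally in $W-R$.

By \cite[Proposition 5.4]{Wa} there is a product region between them. If it misses $R$, then by minimality $F$ and $F'$ are parallel in $W-R$. Otherwise it contains a component of $R$, and $F$ is parallel to such a component by \cite[Proposition 3.1]{Wa}. So there are at most $2|R|+1$ choices in each isotopy class. Annuli are boundary parallel, and can be added in boundedly many ways.

The hulls are now fixed, and the shallow ones were dealt with in Section 2. Let $H$ and $H'$ have the same hull $X$, which is not shallow, and be isotopic in $W$. By uniqueness of hulls, some homeomorphism $\varphi$ isotopic to the identity preserves $X$ and takes $H$ to $H'$. At the cost of a bounded factor, we may suppose that $\varphi$ preserves each boundary curve of the frontier.

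Lift the isotopy to the universal cover of the compact manifold $W$. Let $Q$ be a lift of a non-annular frontier component. Then $\tilde\varphi(Q)$ is a lift with the same stabiliser, and the points that change sides stay within finite distance of $Q$. If $\tilde\varphi(Q)\ne Q$, these points include either a lift of $X$ adjacent to one of the two surfaces, or a whole side of $Q$. The first makes $X$ shallow, and the second makes the component boundary parallel. Hence $\tilde\varphi(Q)=Q$.

So $\varphi$ is homotopic to the identity on each frontier component, and we may suppose that it fixes the frontier. Extend $\varphi|_X$ by the identity outside $X$. The result preserves orientation and acts by conjugation on the non-elementary group $\pi_1X$. By Mostow rigidity and \cite{Wa} it is isotopic to the identity. Thus the different hulls can be treated independently.
\end{proof}

Let $S$ be a system of area at most $A$. Call $t\in[0,1)$ \emph{regular} if $S$ meets $\partial\Theta_t$ transversely, in curves of total length at most $100A$. By the coarea formula, the other values have measure at most $1/100$. For regular $t$ no curve of intersection is the meridian of a tube. So those trivial in $S$ are trivial in $\partial\Theta_t$. Only boundedly many are non-trivial in $\partial\Theta_t$.

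Choose some of the cusps and tubes, and let $Y_t$ be the union of their tori at depth $t$. Let $\kappa(S,t)$ consist of the curves of $S\cap Y_t$ that are essential in $S$. For strongly irreducible $S$ and regular $t$, define the \emph{signs of $(S,t)$} as follows.
\begin{itemize}
\item If $\kappa(S,t)\neq\emptyset$, they are the signs of the compression curves that miss $\kappa(S,t)$.
\item If $\kappa(S,t)=\emptyset$, move $S$ off $Y_t$ by a disc swap, and take the signs of the compression discs that miss $Y_t$.
\end{itemize}

Neighbours across a ball that misses $Y_t$ have the same $\kappa$ and the same signs. A compression curve in a ball that misses $Y_t$ contributes its sign, by Lemma \ref{ball}. If some curve of $\kappa(S,t)$ is trivial in $Y_t$, then an innermost one is a compression curve, and its sign is the only sign.

\begin{lemma}\label{signs}
If $(S,t)$ and $(S,t')$ each have exactly one sign, then these signs agree.
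\end{lemma}

\begin{proof}
Let $t<t'$. Suppose that an essential curve of $S$ is trivial in $Y_t\cup Y_{t'}$. Then an innermost such curve contributes its sign at both levels.

Otherwise, remove all trivial curves of intersection by disc swaps, which does not change the signs. The components of $(Y_t\cup Y_{t'})-S$ are now $\pi_1$-injective annuli and whole tori. So each sign at a level is realised by a compression disc that misses that level.

It is enough to find a compression disc that misses both levels. If there is none, the pieces of $S$ beyond $Y_t$ are incompressible in regions with abelian fundamental group. They are therefore annuli, and their cores are non-trivial in $W$. A compression disc that misses $Y_t$ cannot then lie beyond $Y_t$. So it misses $Y_{t'}$ after all.
\end{proof}

In the third lemma $Y_t=\partial\Theta_t$. We call $\kappa(S,t)$ \emph{peripheral} if all its curves are.

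\begin{lemma}\label{tidy}
Let $S$ have area at most $A$ and no annular component, and let $t$ be regular. Suppose either that $S$ is incompressible, or that $S$ is connected, has non-abelian image in $\pi_1W$, has no compression curve in a $\delta$-ball, and has $\kappa(S,t)$ peripheral. Then $S$ is isotopic to a surface $S^*$ with these properties.
\begin{enumerate}
\item $S^*\cap\Theta_t$ has boundedly many components, each of bounded diameter. The rest of $S^*$ consists of discs of bounded diameter close to $Y_t$, vertical annuli running out of the cusps, and annuli bounded by non-peripheral curves of $\kappa(S,t)$.
\item Let $S$ be connected, with $\kappa(S,t)$ peripheral. Then the isotopy fixes a subsurface whose complement in $S^*$ consists of discs of bounded diameter and the vertical annuli. Only boundedly many isotopy classes arise for which $S^*\cap\Theta_t$ meets a given set of bounded diameter.
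\item In the situation of (2), a compression curve in a $2\delta$-ball that misses $Y_t$ gives one for $S^*$ in the concentric $3\delta$-ball. Given a regular $t'\le t-1/10$, we may arrange that $S^*\cap Y_{t'}$ is a union of curves of $S\cap Y_{t'}$, including all those that are essential and non-peripheral.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z$ be the union of those components of $S$ cut along $Y_t$ that have non-abelian image in $\pi_1S$. Then $Z\subset\Theta_t$, and $S-Z$ consists of discs and annuli. No curve of $\kappa(S,t)$ is trivial in $Y_t$. So by a disc swap we may cap off the trivial curves of $\partial Z$ just beyond $Y_t$, and remove all other trivial curves of intersection.

Any annuli that remain in $\Theta_t$ are boundary parallel, and enclose no component of $Z$. Push them out of $\Theta_t$. The annuli that run out of the cusps can then be made vertical.

Triangulate $\Theta_1$, with $Y_0$ as a subcomplex, by simplices that are much smaller than $\delta$ and boundedly bilipschitz to a standard simplex. A uniformly bilipschitz change of depth carries this to a triangulation of $\Theta_t$, with $Y_{t'}$ as a subcomplex if $t'$ is given. Take the dual cells, cut along $Y_{t'}$.

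As in the Federer--Fleming deformation theorem, choose the barycentres at random from the middle parts of the simplices. By Crofton's formula, the expected number of points in which $Z$ meets the dual edges is at most a bounded multiple of
\[
\operatorname{area}(S)+\operatorname{length}\bigl(S\cap(Y_t\cup Y_{t'})\bigr).
\]
Fix a choice for which this number is bounded.

By Lemma \ref{ball}, every curve of $S$ in a cell is trivial. So whenever the part of $Z$ in a cell is compressible in that cell, we may make a disc swap. This creates no new intersections with the faces, and no essential curve in a cell.

Eventually $Z$ meets every cell in discs. Each of these meets an edge, since no component of $Z$ is a sphere or a disc. Thus $Z$ consists of boundedly many discs, and it is determined by boundedly many arcs in the faces. A set of bounded diameter meets boundedly many cells, by volume comparison. This proves (1) and (2).

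The essential non-peripheral curves on $Y_{t'}$ lie in $Z$ and are never altered. A compression curve that misses $Y_t$ also lies in $Z$. It can be rerouted through the new discs, each of which lies in a cell. This proves (3).
\end{proof}

\subsection*{The induction}
Give a connected system the complexity $(k,a)$, where $k$ is its size and $a$ is the number of frontier components of its hull. We put $a=2$ if the system is incompressible. Then $2\le a\le k\le k_0$. Order these pairs lexicographically. We prove the following by induction.

\smallskip\noindent\emph{Suppose that $|\Gamma|$ is at most $k_0$ times the number of pairs later than $(k,a)$. Then $W=M_\Gamma$ contains boundedly many connected systems of complexity $(k,a)$, up to isotopy.}
\smallskip

With Lemma \ref{assemble}, this gives Theorem \ref{hyp}. Note that $W$ has Heegaard genus at most $h'$, and so has boundedly many cusps. The case $k=2$ of annuli follows from the two slope rule.

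Let $Y$ be a union of tori of $\partial\Theta_t$. We say that a connected system $S$ is \emph{cut by $Y$} if, after an isotopy, the following hold.
\begin{itemize}
\item $S$ meets every torus of $Y$.
\item $S\cap Y$ consists of boundedly many curves, all non-trivial in $W$ and not all peripheral.
\item Either no compression curve misses $Y$, or compression curves of both signs do.
\end{itemize}
In particular, if $\kappa(S,t)$ is not peripheral, and $(S,t)$ has no sign or both signs, then $S$ is cut by the tori that meet $\kappa(S,t)$.

\emph{A given $Y$ cuts only boundedly many systems of size $k$.} To see this, note that $Y$ involves at most $k_0$ tubes, since different tubes give non-parallel curves in $S$. Compression discs whose boundaries miss $Y$ can be moved off $Y$. So outside the tubes and cusps of $Y$, the surface $S$ is a system whose components have size less than $k$. It is counted by induction and Lemma \ref{assemble}.

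The part of $S$ in a tube is counted rel boundary by Lemma \ref{handle}. The part in a cusp is counted by Proposition \ref{seifert}, because a homeomorphism of $T^2\times I$ that fixes one end is isotopic to the identity rel that end.

We may thus disregard all surfaces that are cut using only cusps and tubes from a list of bounded length.

\medskip\noindent\textbf{Case 1: Incompressible surfaces.}
Disregard those cut by cusp tori. Among the rest, take a maximal disjoint family $G$ of non-isotopic surfaces. It has at most $q_0$ members. Apply Theorem \ref{area} and Lemma \ref{tidy} to obtain $G^*$. Do the same for any other of the surfaces, $F$, to obtain $F^*$. The only annuli that these have in the cusps are vertical.

If $F^*$ misses $G^*$, then $F$ is isotopic to a member of $G$, by maximality. Otherwise either both have annuli in the same tube, or their parts in $\Theta_1$ come within bounded distance of each other.

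In the latter case, if $F^*$ has no annulus in a tube, it is counted by Lemma \ref{tidy}(2). In every remaining case, $F$ is cut by the torus of a tube at bounded distance from $G^*\cap\Theta_1$. There are boundedly many such tubes.

\medskip\noindent\textbf{Case 2: Strongly irreducible surfaces.}
Frontier components have size less than $k$. So by induction and Lemma \ref{assemble}, we may fix the hull $X$ and the signs of its frontier components. We may assume that $X$ is not shallow, so that $\pi_1X$ is non-abelian. Let $\mathcal H$ be the family of surfaces with this hull.

Go through the short geodesics of $W$ in turn. If $X$ can be isotoped off the next one in the current manifold, do so, carrying $\mathcal H$ along, and drill that geodesic out. This changes neither hulls nor compression curves. The number of geodesics drilled is not bounded, so we shall not apply the inductive hypothesis in these manifolds.

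\smallskip\noindent\textbf{Case 2a: The process stops at a geodesic $\gamma$ in a manifold $W'$.}
Let $R$ be the non-annular part of the frontier, and let $H\in\mathcal H$. Apply Theorem \ref{area} to $H\cup R$ in $W'$, and let $Y_t$ be the torus around $\gamma$.

At suitable regular levels, the first surface of the sequence has the sign $-$ and the last has the sign $+$. Consecutive surfaces have the same signs at some common regular level. So by Lemma \ref{signs}, some $(S_j,t)$ has no sign or both signs.

No curve of $\kappa(S_j,t)$ lies on the copy of $R$. Such a curve would be a longitude of the tube, and then $X$ could be isotoped off $\gamma$. So if $\kappa(S_j,t)\ne\emptyset$, then $H$ is cut by $Y_t$ in $W$.

Otherwise we obtain a copy $H'\cup R'$ that misses $\gamma$. The region of $W'-R'$ containing $H'$ contains a copy of $X$, so it must contain $\gamma$. As $R'$ is incompressible in $W$, the surface $H'$ has the same compressions in $W-\gamma$ as in $W'-\gamma$. Thus it is incompressible or strongly irreducible in $W-\gamma$.

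In the second case, its hull there is not a full hull in $W'$, since $X$ cannot be moved off $\gamma$. Each further compression adds a frontier component. So in both cases $H'$ has complexity less than $(k,a)$ in $W-\gamma$, where it is counted by induction. The geodesic $\gamma$ does not depend on $H$, so this case is complete.

\smallskip\noindent\textbf{Case 2b: All short geodesics are drilled.}
Call the resulting manifold $N$, and let $Y_t=\partial\Theta_t$. By Sullivan's theorem, only boundedly many cusps of $N$ contain a non-trivial loop homotopic into $X$. Disregard the members of $\mathcal H$ that are cut in $W$ by the corresponding tori.

For each remaining $H$, take a sequence in $N$ from Theorem \ref{area}. Whenever $\kappa(S_j,t)$ is not peripheral, $(S_j,t)$ has exactly one sign. By Lemma \ref{signs} this sign does not depend on $t$.

\emph{Label} $S_j$ with a sign if either of the following holds:
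\begin{itemize}
\item a $\delta$-ball contains a compression curve of that sign;
\item the regular $t$ for which $\kappa(S_j,t)$ is not peripheral, and $(S_j,t)$ has that sign, have measure greater than $1/10$.
\end{itemize}
The first surface is labelled $-$. Indeed, its small compression curve lies either in a $\delta$-ball or beyond depth $1$, and in the latter case no $\kappa(S_1,t)$ is peripheral. Similarly, the last surface is labelled $+$.

Let $S$ be equal or adjacent to a surface labelled $-$. Then $S$ has a negative compression curve in a $2\delta$-ball, or it has $-$ as its only sign on a set of regular levels of measure greater than $1/20$. This cannot hold for both signs at once. Two curves of opposite signs would lie in one ball, contrary to Lemma \ref{ball}. A curve would contribute its sign at a level of the other sign. Two levels of opposite signs would contradict Lemma \ref{signs}.

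Hence there is a non-empty run of unlabelled surfaces that is preceded by a label $-$ and followed by a label $+$. Rename it $S_1,\dots,S_q$, repeating a term if necessary so that $q\ge2$. Lemma \ref{tidy} applies to each $S_j$, for all $t$ outside a set of measure $11/100$. Choose surfaces $S_j^*$. For $j=1$ and $j=q$, make the choice so that part (3) of that lemma applies to the curve, or to one of the levels $t'$, just described.

Fix one surface $P$ obtained in this way from one member of $\mathcal H$, and adjust it to be vertical beyond depth $0$. Choose a connected set $U\subset\Theta_1$ of bounded diameter that contains $P\cap\Theta_1$, and that either has volume greater than $4A$ or is all of $\Theta_1$. Let $\rho$ be a bounded number that exceeds $100A+1$ and the diameters of the discs in Lemma \ref{tidy}.

By Lemma \ref{tidy}(2), there are boundedly many $H$ for which some $S_j^*$ comes within distance $\rho$ of $U$. We finish by showing that there are no others. Suppose that all the $S_j^*$ stay further away than this. In particular they all miss $P$.

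\smallskip\emph{The surface $S_1^*$ has a negative compression disc that misses $P$.}
If it has a negative compression curve in a $3\delta$-ball, this follows from Lemma \ref{ball}. Otherwise, use the level $t'$.

The discs in $Y_{t'}$ bounded by curves of $S_1^*$ have diameter at most $100A$, so they miss $P$. An innermost one either is a compression disc, necessarily negative, or permits a disc swap in $N-P$. So we may suppose that there are none. Then some negative compression disc misses $Y_{t'}$.

If this disc lies beyond $Y_{t'}$, it can be moved off the vertical annuli of $P$. If not, then $S_1^*\cap\Theta_{t'}$ is compressible in $\Theta_{t'}$. By Lemma \ref{off} it is compressible in the complement of $P$, and the disc is negative because it misses $Y_{t'}$.

In the same way, $S_q^*$ has a positive compression disc that misses $P$.

\smallskip
If $P$ does not separate, pass to the infinite cyclic cover dual to it. The hull of $P$ lifts, and we keep the same names for one lift of $P$ and its hull. Lift $S_1^*$ so that it is isotopic to a copy of $H$ in this hull, and lift the other $S_j^*$ along the given isotopies. Replace $U$ by the component of its preimage that meets $P$. All these surfaces now separate.

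\smallskip\emph{The set $U$ lies on the same side of every $S_j^*$.}
The isotopy from $S_j^*$, through $S_j$ and $S_{j+1}$, to $S_{j+1}^*$ moves only discs and peripheral annuli. Lift each disc to the universal cover, and cone both of its positions to a point of its boundary. Lift each annulus to the cover determined by its core, and cone both of its positions to the parabolic fixed point.

In these covers, the 3-chain swept out by the isotopy and the difference of the two cones have the same boundary. Their supports together are not everything, so the chains are equal. Hence every point that changes sides lies in one of the cones.

The cones on the discs of $S_j^*$ and $S_{j+1}^*$ miss $U$, and those on the vertical annuli have no volume. In curvature at most $-1/4$, the volume of a cone is at most the area of its base. So the other cones have total volume at most $4A$. They cannot cover $U$, which is connected and misses both surfaces. This proves the assertion.

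\smallskip
By symmetry, suppose that $U$, and hence $P$, lies on the negative side. Then all positive compression discs for $S_1^*$ miss $P$, and so does one negative disc. Thus $S_1^*$ is strongly irreducible in the complement of $P$, and has a hull there whose frontier is incompressible in that complement.

By Lemma \ref{off} this frontier, and with it $S_1^*$, can be isotoped off the hull of $P$. But $S_1^*$ carries the whole fundamental group of that hull. This group therefore fixes two vertices, and hence an edge, of the tree dual to the frontier of the hull. So it is the group of a frontier component, and $X$ is shallow.

This contradiction completes the induction and the proof of Theorem \ref{hyp}. \qed

\begin{thebibliography}{99}

\bibitem{BDS} D. Bachman, R. Derby-Talbot and E. Sedgwick, \emph{Surfaces that become isotopic after Dehn filling}, Comm. Anal. Geom. \textbf{23} (2015).

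\bibitem{BSS} D. Bachman, S. Schleimer and E. Sedgwick, \emph{Sweepouts of amalgamated 3-manifolds}, Algebr. Geom. Topol. \textbf{6} (2006).

\bibitem{Bo} F. Bonahon, \emph{Cobordism of automorphisms of surfaces}, Ann. Sci. \'Ecole Norm. Sup. \textbf{16} (1983).

\bibitem{Bu} R. Budney, \emph{JSJ-decompositions of knot and link complements in $S^3$}, Enseign. Math. \textbf{52} (2006).

\bibitem{CG} A. Casson and C. Gordon, \emph{Reducing Heegaard splittings}, Topology Appl. \textbf{27} (1987).

\bibitem{Co} A. Coward, \emph{Algorithmically detecting the bridge number of hyperbolic knots}, arXiv:0710.1262.

\bibitem{ES} M. Eudave-Mu\~noz and J. Shor, \emph{A universal bound for surfaces in 3-manifolds with a given Heegaard genus}, Algebr. Geom. Topol. \textbf{1} (2001).

\bibitem{FP} D. Futer and J. Purcell, \emph{Explicit Dehn filling and Heegaard splittings}, Comm. Anal. Geom. \textbf{21} (2013).

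\bibitem{HS} C. Hayashi and K. Shimokawa, \emph{Thin position of a pair (3-manifold, 1-submanifold)}, Pacific J. Math. \textbf{197} (2001).

\bibitem{He} J. Hempel, \emph{3-manifolds}, Princeton Univ. Press, 1976.

\bibitem{Ja} Y. Jang, \emph{Characterization of 3-bridge links with infinitely many 3-bridge spheres}, arXiv:1105.3792.

\bibitem{Jo} K. Johannson, \emph{Topology and combinatorics of 3-manifolds}, Lecture Notes in Math. 1599, Springer, 1995.

\bibitem{Ke} D. Ketover, \emph{Genus bounds for min-max minimal surfaces}, J. Differential Geom. \textbf{112} (2019).

\bibitem{La} M. Lackenby, \emph{An algorithm to determine the Heegaard genus of simple 3-manifolds}, Algebr. Geom. Topol. \textbf{8} (2008).

\bibitem{LT} M. Lackenby and A. Tsvietkova, \emph{Polynomially many surfaces of fixed Euler characteristic in a hyperbolic 3-manifold}, arXiv:2603.03716.

\bibitem{Li} T. Li, \emph{Heegaard surfaces and measured laminations, I: the Waldhausen conjecture}, Invent. Math. \textbf{167} (2007).

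\bibitem{MY} W. Meeks and S.-T. Yau, \emph{The classical Plateau problem and the topology of three-dimensional manifolds}, Topology \textbf{21} (1982).

\bibitem{Ot} J.-P. Otal, \emph{Pr\'esentations en ponts du n\oe ud trivial}, C. R. Acad. Sci. Paris \textbf{294} (1982); \emph{Pr\'esentations en ponts des n\oe uds rationnels}, London Math. Soc. Lecture Note Ser. \textbf{95} (1985).

\bibitem{Oz1} M. Ozawa, \emph{Non-minimal bridge positions of torus knots are stabilized}, arXiv:1006.1026.

\bibitem{Oz2} M. Ozawa, \emph{Canonical well-orderings of double coset spaces of braid groups and bridge positions of links}, arXiv:2604.07790.

\bibitem{Pi} J. Pitts, \emph{Existence and regularity of minimal surfaces on Riemannian manifolds}, Princeton Univ. Press, 1981.

\bibitem{ST} M. Scharlemann and A. Thompson, \emph{Thin position for 3-manifolds}, Contemp. Math. \textbf{164} (1994).

\bibitem{STo} M. Scharlemann and M. Tomova, \emph{Alternate Heegaard genus bounds distance}, Geom. Topol. \textbf{10} (2006).

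\bibitem{Su} D. Sullivan, \emph{A finiteness theorem for cusps}, Acta Math. \textbf{147} (1981).

\bibitem{Wa} F. Waldhausen, \emph{On irreducible 3-manifolds which are sufficiently large}, Ann. of Math. \textbf{87} (1968).

\end{thebibliography}

\end{document}
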